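\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\HH}{H}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title[K3 surfaces of Picard rank one over $\FF_2(t)$]{Rational points and K3 surfaces of Picard rank one over $\FF_2(t)$}
\author{Claude}
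\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit K3 surface over $\FF_2(t)$ which has geometric Picard rank one and a Zariski dense set of rational points. We also prove potential density for every smooth member of a family of K3 surfaces of degree $2$ in characteristic $2$ with at least $14$ moduli.
\end{abstract}

\maketitle
\thispagestyle{empty}
\tableofcontents

\section{Introduction}

Rational points on a K3 surface over a global field are expected to be \emph{potentially dense}, that is, Zariski dense after a finite extension of the field. Over number fields this was proved in \cite{BT00} for surfaces with an elliptic fibration or an infinite automorphism group. A K3 surface of geometric Picard rank one has neither, and it is a long-standing problem to find such surfaces with dense rational points. We solve this problem for global fields of characteristic $2$.

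\begin{maintheorem}\label{thmA}
Let $K$ be a field of characteristic $2$ and let $t\in K$ be transcendental over $\FF_2$. Then the equation
$$w^2+xyzw=x^3z^3+y(x^5+z^5)+x^2y^2z^2+x^3y^3+y^5(x+z)+tx^2y^3z$$
defines a K3 surface $X\subset\PP(1,1,1,3)$ of geometric Picard rank one, and $X(K)$ is Zariski dense in $X$.
\end{maintheorem}

\noindent The closest earlier result is due to Hassett and Tschinkel \cite{HT}, who found K3 surfaces of geometric Picard rank one with dense rational points over function fields of complex curves. As noted in \cite{Schuett}, it is not clear how to adapt their method to a countable field of constants. Over $\QQ$, van Luijk \cite{vL} constructed surfaces of geometric Picard rank one with infinitely many rational points, and asked whether potential density holds for any such surface over a number field. We refer to the preprint \cite{Kar} for a proposed construction in characteristic $0$, and to \cite{Gong} for a recent discussion of the problem. In positive characteristic, dense rational points are known to occur on supersingular K3 surfaces, see for instance \cite{Valloni}, but these have Picard rank $22$. To our knowledge, Theorem \ref{thmA} gives the first example of Picard rank one over a global function field, even if one only asks for potential density.

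The density statement holds in a large family.

\begin{maintheorem}\label{thmB}
Let $K$ be a field of characteristic $2$ which is not algebraic over $\FF_2$. Let $h\in K[x,y,z]$ be any quintic form for which the surface
$$X_h:\quad w^2+xyzw=x^3z^3+y\,h(x,y,z)$$
is smooth. Then the rational points of the K3 surface $X_h$ are potentially dense.
\end{maintheorem}

\noindent These surfaces account for at least $14$ of the $19$ moduli of K3 surfaces of degree $2$ (Proposition \ref{moduli}), and the generic one has geometric Picard rank one (Corollary \ref{generic}). In Theorem \ref{thmA} no extension of the ground field is needed, for the following geometric reason.

\begin{maintheorem}\label{thmC}
Let $K$ be any field of characteristic $2$. Let $c\in K[x,y,z]$ be a cubic form for which the surface
$$X:\quad w^2+xyzw=x^3z^3+y(x^5+z^5)+x^2y^2z^2+y^3c(x,y,z)$$
is smooth. Then the images of the non-constant $K$-morphisms $\PP^1_K\to X$ have Zariski dense union.
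\end{maintheorem}

\noindent Our method is specific to characteristic $2$. It gives no information over number fields or in odd characteristic, and it does not reach the general K3 surface of degree $2$.

\subsection{The role of characteristic $2$}
We follow the strategy of Bogomolov and Tschinkel \cite{BT99,BT00}, which is to cover the surface by curves of genus one and to propagate points using the group law. On a double plane there is a classical supply of such curves, namely the preimages of the lines tangent to the branch curve. For a recent use of genus one curves over lines, see \cite{CT}. Outside characteristic $2$ the branch curve is a smooth sextic, so the family is parametrised by a curve of genus $10$, which has too few rational points.

In characteristic $2$, a separable double plane $w^2+gw=f$ is an Artin--Schreier cover, and it is branched along the \emph{cubic} $g=0$. When this cubic contains a line, we obtain a family of genus one curves parametrised by $\PP^1$. The image in the surface of a general member has a node, and the two branches at the node define a double cover of the parameter line. For the surfaces $X_h$, most of the polar terms in the Artin--Schreier equation of this cover cancel, and its components have genus at most one. The duplication formula then shows that the two branches differ by a point of infinite order.

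The Artin--Schreier description also controls the Picard rank. The traces of Frobenius in the pencil of Theorem \ref{thmA} are the Fourier transform of the traces in a pencil of curves of genus $2$. By Parseval's identity and Katz's diophantine criterion for irreducibility \cite{Katz}, the computation of the Picard rank comes down to counting points on a single curve over $\FF_2$ and $\FF_4$.

\subsection*{Outline of the paper}
In \S 2 we collect the basic properties of the surfaces $X_h$. In \S 3 we construct the family of genus one curves and the point of infinite order. In \S 4 we prove that the pencil in Theorem \ref{thmA} has irreducible monodromy. In \S 5 we deduce the three theorems.

\subsection{Conventions}
All ground fields have characteristic $2$, and $q$ is always a power of $2$. We write $\psi_q(u)=(-1)^{\Tr_{\FF_q/\FF_2}(u)}$ for the standard additive character of $\FF_q$. The geometric Picard rank of a surface $X$ is denoted by $\rho(X)$. \'Etale cohomology has coefficients in $\QQ_3$, and $\Fr$ is the geometric Frobenius.

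\section{Double planes in characteristic $2$}
In this section we introduce the surfaces $X_h$, count their moduli, and express their number of points over a finite field as an exponential sum.

\subsection{Smoothness and moduli}

\begin{definition}\label{defX}
Let $h$ be a quintic form in $x,y,z$ over a field $K$, and put $f=x^3z^3+yh$. We define $X_h\subset\PP(1,1,1,3)$ by the equation $w^2+xyzw=f$, and we let $\pi:X_h\to\PP^2$ be the projection. We write
$$h=a(x,z)+y\,b(x,z)+y^2c(x,y,z),\qquad a(x,z)=\sum_{i=0}^5a_ix^iz^{5-i},$$
where $a,b,c$ are forms of degrees $5,4,3$. On the chart $z=1$ we omit $z$ from the notation.
\end{definition}

\begin{lemma}\label{smooth}
The singular points of $X_h$ over $\overline K$ are its points satisfying
\begin{equation}\label{sing}
xyz=yzw+f_x=xzw+f_y=xyw+f_z=0.
\end{equation}
If $X_h$ is smooth, then it is a K3 surface, $\pi^*\mathcal O(1)$ is a polarisation of degree $2$, and $a_0a_5\neq0$.
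\end{lemma}
\begin{proof}
The surface misses the vertex $[0:0:0:1]$, so the first claim is the Jacobian criterion. If $X_h$ is smooth, then its canonical bundle is trivial by adjunction. The map $\pi$ is finite with $\pi_*\mathcal O_{X_h}=\mathcal O\oplus\mathcal O(-3)$, so $\HH^1(X_h,\mathcal O_{X_h})=0$. Finally, $[0:0:1:0]$ satisfies \eqref{sing} if $a_0=0$, and $[1:0:0:0]$ does so if $a_5=0$.
\end{proof}

\begin{definition}\label{defY}
For an element $t$ of a field, let $Y_t$ be the surface $X_h$ with
$$h=x^5+z^5+x^2yz^2+x^3y^2+y^4(x+z)+tx^2y^2z.$$
For $t$ transcendental, this is the surface of Theorem \ref{thmA}.
\end{definition}

\begin{lemma}\label{Ysmooth}
If $t^2+t+1\neq0$, then $Y_t$ is smooth.
\end{lemma}
\begin{proof}
We have
\begin{align*}
f_x&=x^2z^3+x^4y+x^2y^3+y^5,\\
f_y&=x^5+z^5+x^3y^2+y^4(x+z)+tx^2y^2z,\\
f_z&=x^3z^2+yz^4+y^5+tx^2y^3.
\end{align*}
Consider a point of $Y_t$ satisfying \eqref{sing}. If $y=0$, then $f_x=0$ gives $xz=0$, and so $xzw+f_y=x^5+z^5\neq0$. We may therefore assume that $y=1$, so that $xz=0$.

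If $x=0$, then \eqref{sing} gives $zw=1$ and $z^4=1$. Hence $z=w=1$, which contradicts $w^2=f=z^5+z$.

If $z=0$, then \eqref{sing} gives $x^4+x^2+1=0$, so $x$ is a primitive cube root of unity. Moreover $w^2=f=x^5+x^3+x=0$. The last equation of \eqref{sing} now reads $tx^2=1$, so $t^2+t+1=0$.
\end{proof}

\begin{proposition}\label{moduli}
Over an algebraically closed field, the smooth surfaces $X_h$ fill out a locus of dimension at least $14$ in the moduli space of polarised K3 surfaces of degree $2$.
\end{proposition}
\begin{proof}
By Lemma \ref{Ysmooth}, the quintics $h$ with $X_h$ smooth form a dense open subset of $\mathbb A^{21}$. It suffices to show that each polarised isomorphism class meets it in a set of dimension at most $7$.

A polarised isomorphism induces an isomorphism of section rings. It is therefore given by a linear substitution in $x,y,z$, together with a substitution of $w$ by a multiple of $w$ plus a cubic form. The linear part preserves the branch locus $xyz=0$, so it is the product of a permutation matrix and a diagonal matrix. Thus each isomorphism class is a union of at most six sets, within each of which any two surfaces are related by a substitution with diagonal linear part. After rescaling, such a substitution has the form
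$$(x,y,z,w)\mapsto(\alpha x,\ y,\ \gamma z,\ \alpha\gamma(w+s))$$
with $s$ a cubic form. It replaces $f$ by $(\alpha\gamma)^{-2}f(\alpha x,y,\gamma z)+s^2+xyzs$. Setting $y=0$, we obtain the condition
$$\alpha\gamma\,x^3z^3+s(x,0,z)^2=x^3z^3.$$
Hence $\alpha\gamma=1$ and $y$ divides $s$, which leaves $1+6=7$ parameters.
\end{proof}

\subsection{Points over finite fields}
We will use twice that the geometric Picard rank is unchanged by extension of the ground field, and cannot drop under specialisation in a smooth projective family \cite[Section 3]{MP}.

\begin{lemma}\label{count}
Let $h$ be defined over $\FF_q$. Then $\#X_h(\FF_q)=q^2+q+1+S$, where
$$S=\sum_{x,y\in\FF_q^\times}\psi_q\left(\frac{f(x,y)}{x^2y^2}\right).$$
If $X_h$ is smooth, then $S$ is the trace of $\Fr$ on the orthogonal complement of the polarisation in $\HH^2(X_{h,\overline{\FF}_q},\QQ_3)$.
\end{lemma}
\begin{proof}
Above a point of $\PP^2(\FF_q)$ with $xyz=0$ there is exactly one rational point, as $\FF_q$ is perfect. Above $[x:y:1]$ with $xy\neq0$, the substitution $w=xyW$ gives $W^2+W=f/(xy)^2$, which has $1+\psi_q(f/(xy)^2)$ solutions. This proves the first claim. The second follows from the Lefschetz trace formula, because a K3 surface has no odd cohomology and the polarisation contributes the eigenvalue $q$.
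\end{proof}

\begin{corollary}\label{not22}
If $X_h$ is smooth, then $\rho(X_h)\neq22$.
\end{corollary}
\begin{proof}
The smooth surfaces $X_h$ form a family over an open subscheme of $\mathbb A^{21}_{\FF_2}$. By specialising to a closed point we may assume that $h$ is defined over some $\FF_q$. If $\rho(X_h)=22$, then after enlarging $\FF_q$ the second cohomology is spanned by classes of line bundles defined over $\FF_q$. Lemma \ref{count} then gives $S=21q$, which is even. However, $S$ is a sum of $(q-1)^2$ signs, so it is odd.
\end{proof}

\section{Curves of genus one}
In this section $K$ is any field of characteristic $2$, and $X=X_h$ is smooth over $K$. We construct a curve of genus one over the rational function field $K(\xi)$ which dominates $X$, and we find two points on it whose difference has infinite order. We work on the chart $z=1$.

\subsection{A family of lines}
Put
\begin{equation}\label{defm}
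m=\xi+\frac{a(\xi^2)}{\xi^4}\in K(\xi).
\end{equation}
Since $a_0a_5\neq0$, the orders of $m$ at $\xi=0$ and $\xi=\infty$ are
$$\ord_0(m)=-4,\qquad\ord_\infty(m)=-6.$$
We restrict the equation of $X$ to the line $x=\xi^2+my$ and substitute $w=\xi^3+yv$. The result is
\begin{equation}\label{defN}
y^2(v^2+xv)=x^3+\xi^6+\xi^3xy+y\,a(x)+y^2\bigl(b(x)+y\,c(x,y)\bigr).
\end{equation}

\begin{lemma}\label{divisible}
On the line $x=\xi^2+my$, the right hand side of \eqref{defN} equals $y^2G(x)$ for a polynomial
$$G(x)=g_0+g_1x+g_2x^2+g_3x^3+g_4x^4\in K(\xi)[x].$$
Writing $a'$ for the derivative of $a(x)$, we have
\begin{equation}\label{Gvalue}
G(\xi^2)=\xi^2m^2+\xi^3m+m\,a'(\xi^2)+b(\xi^2).
\end{equation}
\end{lemma}
\begin{proof}
The right hand side of \eqref{defN} becomes a polynomial in $y$ of degree at most $6$ with no constant term. The coefficient of $y$ is $\xi^4m+\xi^5+a(\xi^2)$, which vanishes by \eqref{defm}. The coefficient of $y^2$ is the expression in \eqref{Gvalue}. It remains to divide by $y^2$ and substitute $y=(x+\xi^2)/m$.
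\end{proof}

\begin{definition}\label{defC}
Let $C$ be the curve over $K(\xi)$ obtained by completing the affine curve
$$v^2+xv=G(x)$$
to a quartic in $\PP(1,1,2)$. Let $\nu$ be the rational map from $C$ to $X$ given by
$$(x,v)\longmapsto(x,y,w),\qquad y=\frac{x+\xi^2}{m},\quad w=\xi^3+yv.$$
Fix an algebraic closure $\Omega$ of $K(\xi)$ and an extension of $\ord_0$ to $\Omega$. We define
$$\lambda=\xi^2\,(g_3+\sqrt{g_4}),\qquad\mu=\xi^{-2}(g_1+\sqrt{g_0})$$
in $\Omega$, and we let $P,Q\in C(\Omega)$ be the two points with $x=\xi^2$.
\end{definition}

\begin{lemma}\label{orders}
We have $\lambda\neq0$, $\ord_0(\lambda)\geq-2$ and $\ord_0(\mu)=-10$.
\end{lemma}
\begin{proof}
Write $G=G_1+G_2$, where $G_2=b(x)+y\,c(x,y)$ with $y=(x+\xi^2)/m$. The functions $1/m$ and $\xi^2/m$ are regular at $\xi=0$ and at $\xi=\infty$, so the same holds for the coefficients of $G_2$. By \eqref{defN}, the polynomial $G_1$ satisfies
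$$(x^2+\xi^4)\,G_1=m^2(x^3+\xi^6)+m(x+\xi^2)\bigl(\xi^3x+a(x)\bigr).$$
We compare the coefficients of $x^6,x^5,x$ and $1$. Modulo functions which are regular at $0$ and $\infty$, this gives
\begin{align*}
g_4&\equiv a_5m, & g_1&\equiv\xi^{-4}(a_0+a_1\xi^2+\xi^5)\,m,\\
g_3&\equiv(a_4+a_5\xi^2)\,m, & g_0&\equiv\xi^2m^2+a_0\xi^{-2}m.
\end{align*}
As $a_5\neq0$, we get $\ord_\infty(g_3)=-8$ and $\ord_\infty(g_4)=-6$. Hence $g_3^2\neq g_4$, and so $\lambda\neq0$. As $a_0\neq0$, we get
$$\ord_0(g_4)\geq-4,\quad\ord_0(g_3)\geq-4,\quad\ord_0(g_1)=-8,\quad\ord_0(g_0)\geq-6,$$
and the remaining two claims follow.
\end{proof}

\subsection{A point of infinite order}

\begin{lemma}\label{nontorsion}
Let $k$ be an algebraically closed field of characteristic $2$ with a valuation $\ord$. Let $\lambda,\mu\in k^\times$ and $e\in k$, and let $E$ be the smooth projective model of
$$W^2+W=U+\frac{\lambda\mu}{U}+e.$$
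Then $E$ has genus one. If $\ord(\mu)<\min\{0,\ord(\lambda)\}$, then the difference of the two points with $U=\lambda$ has infinite order in $\Pic^0(E)$.
\end{lemma}
\begin{proof}
Putting $V=UW$ gives the Weierstrass equation
$$V^2+UV=U^3+eU^2+\lambda\mu U,$$
whose discriminant is $(\lambda\mu)^2\neq0$. The two points with $U=\lambda$ are $R_0$ and $-R_0$ for some $R_0\in E(k)$, so we must show that $2R_0$ has infinite order. For a point $R$ with $U(R)\neq0,\infty$, the duplication formula reads
$$U(2R)=U(R)^2+\left(\frac{\lambda\mu}{U(R)}\right)^2.$$
Consider the condition
\begin{equation}\label{deep}
\ord U(R)<0\quad\text{and}\quad2\ord U(R)<\ord(\lambda\mu).
\end{equation}
If $R$ satisfies \eqref{deep}, then $\ord U(2R)=2\ord U(R)$, and so $2R$ also satisfies \eqref{deep}. Now $U(2R_0)=\lambda^2+\mu^2$ has valuation $2\ord(\mu)<0$, and
$$4\ord(\mu)<2\ord(\mu)<\ord(\lambda\mu).$$
Thus $2R_0$ satisfies \eqref{deep}. By induction $\ord U(2^nR_0)=2^n\ord(\mu)$ for all $n\geq1$, so the points $2^nR_0$ are pairwise distinct.
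\end{proof}

\begin{proposition}\label{genusone}
The curve $C$ is smooth of genus one, and $P-Q$ has infinite order in $\Pic^0(C_\Omega)$. The map $\nu$ extends to a dominant morphism of $K$-schemes $C\to X$.
\end{proposition}
\begin{proof}
A singular point of $C_\Omega$ must lie over $x=0$ or $x=\infty$. The point over $x=0$ has $v=\sqrt{g_0}$, and it is singular exactly when $v=g_1$, that is, when $\mu=0$. In the same way, the point over $x=\infty$ is singular exactly when $\lambda=0$. So $C$ is smooth by Lemma \ref{orders}.

Over $\Omega$, the substitution
$$v=\sqrt{g_0}+xW+\sqrt{g_4}\,x^2,\qquad U=\lambda\xi^{-2}x$$
transforms the equation of $C$ into $W^2+W=U+\lambda\mu/U+g_2$, and $P,Q$ become the points with $U=\lambda$. The first statement now follows from Lemmas \ref{orders} and \ref{nontorsion}.

The map $\nu$ extends to a morphism because $C$ is a regular curve and $X$ is proper. In the function field of $C$, the element $y$ is transcendental over $K(\xi)$, and $x=\xi^2+m(\xi)y$ is a non-constant rational function of $\xi$ over $K(y)$. Hence $x$ and $y$ are algebraically independent over $K$, and $\nu$ is dominant.
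\end{proof}

\subsection{The field of definition of the point}
The points $P$ and $Q$ are defined over an Artin--Schreier extension of $K(\xi)$, which we now compute.

\begin{definition}
We attach to $h$ the Laurent polynomial
$$\delta(x)=\frac{(a_0+a_2x^2+a_4x^4)(a_1+a_3x^2+a_5x^4)}{x^4}+\frac{b(x)}{x^2}.$$
\end{definition}

\begin{lemma}\label{branches}
Let $L$ be an extension of $K(\xi)$ containing an element $r$ with $r^2+r=\delta(\xi^2)$. Then the two points of $C$ with $x=\xi^2$ are defined over $L$.
\end{lemma}
\begin{proof}
We must solve $v^2+\xi^2v=G(\xi^2)$ in $L$. In this proof we write $a,a',b$ for the values of these polynomials at $\xi^2$. Put
$$v=\xi m+\frac{a'}{\xi}+\xi^2r.$$
Then
$$v^2+\xi^2v=\xi^2m^2+\xi^3m+\frac{(a')^2}{\xi^2}+\xi a'+\xi^4(r^2+r).$$
We add \eqref{Gvalue} and use $ma'=\xi a'+aa'/\xi^4$, which gives
$$v^2+\xi^2v+G(\xi^2)=\frac{(a+\xi^2a')\,a'}{\xi^4}+b+\xi^4(r^2+r).$$
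We have $a'(x)=a_1+a_3x^2+a_5x^4$ and $a(x)+xa'(x)=a_0+a_2x^2+a_4x^4$. The right hand side is therefore $\xi^4(\delta(\xi^2)+r^2+r)=0$.
\end{proof}

Combining these results, we obtain the following source of curves on $X$.

\begin{proposition}\label{dense}
Let $D$ be a smooth, projective, geometrically connected curve over $K$. Suppose that there are $\xi,r\in K(D)$ with $\xi$ non-constant and $r^2+r=\delta(\xi^2)$. Then the images of the non-constant $K$-morphisms $D\to X$ have Zariski dense union. If $D(K)$ is infinite, then $X(K)$ is Zariski dense.
\end{proposition}
\begin{proof}
Put $L=K(D)$. By Lemma \ref{branches} and Proposition \ref{genusone}, the curve $C_L$ is an elliptic curve with an $L$-point of infinite order. Its affine part therefore has infinitely many $L$-points. For each such point $R$, the point $\nu(R)\in X(L)$ extends to a $K$-morphism $\varphi_R:D\to X$.

The coordinates of $\nu(R)$ satisfy $my=x+\xi^2$. If $x$ and $y$ were both constant, then $y\neq0$ and $m$ would be a polynomial in $\xi$, which contradicts $\ord_0(m)=-4$. So $\varphi_R$ is non-constant.

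Let $Z\subset X$ be a closed subset containing $\varphi_R(D)$ for all $R$. Its preimage in the integral curve $C_L$ is closed and infinite, so it is all of $C_L$. As $\nu$ is dominant, $Z=X$. Finally, if $D(K)$ is infinite, then the closure of $X(K)$ contains every $\varphi_R(D)$.
\end{proof}

\section{Monodromy}
In this section we show that the geometric monodromy group of the pencil $Y_t$ acts irreducibly on primitive cohomology. We first prove the corresponding statement for a pencil of curves on $Y_0$.

\subsection{A criterion for irreducibility}
The following criterion is due to Katz, see \cite[Section 7.0]{Katz}. We recall how it follows from the results of Deligne.

\begin{lemma}\label{moment}
Let $B\subset\mathbb A^1_{\FF_2}$ be a non-empty open subscheme. Let $\mathcal F$ be a non-zero lisse $\QQ_3$-sheaf on $B$ which is pure of weight $i$ and has rational traces of Frobenius. Then the geometric monodromy representation of $\mathcal F$ is semisimple. It is absolutely irreducible if and only if
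$$\limsup_{q\to\infty}\ \frac1{q^{\,i+1}}\sum_{u\in B(\FF_q)}\Tr(\Fr_u\mid\mathcal F)^2\leq1.$$
\end{lemma}
\begin{proof}
Semisimplicity is \cite[Th\'eor\`eme 3.4.1(iii)]{Deligne}. Let $d$ be the dimension of the endomorphism algebra of the geometric monodromy representation. It suffices to show that the limit superior equals $d$.

The sheaf $\mathcal E=\mathcal F\otimes\mathcal F^\vee$ is pure of weight $0$, and its trace at $u\in B(\FF_q)$ is $q^{-i}\Tr(\Fr_u\mid\mathcal F)^2$. The group $\HH^0_c(B_{\overline\FF_2},\mathcal E)$ vanishes, and $\HH^1_c$ has weights at most $1$ by \cite[Th\'eor\`eme 3.3.1]{Deligne}. The group $\HH^2_c$ is the twist by $-1$ of the geometric coinvariants of $\mathcal E$, so it has dimension $d$ and is pure of weight $2$. By the trace formula, the expression in the statement for $q=2^n$ equals
$$\gamma_1^n+\dots+\gamma_d^n+O(2^{-n/2})$$
for complex numbers $\gamma_j$ of absolute value $1$. There are arbitrarily large $n$ for which all the $\gamma_j^n$ are as close to $1$ as we wish, so the limit superior is $d$.
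\end{proof}

\subsection{A pencil of curves of genus $2$}

\begin{definition}
For $y\neq0$, let $\Gamma_y\subset Y_0$ be the preimage of the line through $[1:0:0]$ and $[0:y:1]$. It is a projective curve of arithmetic genus $2$, with affine equation
$$w^2+yxw=yx^5+(1+y^3)x^3+y^2x^2+y^5x+y+y^5.$$
Let $B_1\subset\mathbb A^1_{\FF_2}$ be the open subscheme defined by $y(y^7+y^4+1)\neq0$.
\end{definition}

\begin{lemma}\label{nodal}
For all $y\neq0$ the curve $\Gamma_y$ is geometrically integral. It is smooth if $y^7+y^4+1\neq0$. Otherwise it has exactly one singular point, which is an ordinary node.
\end{lemma}
\begin{proof}
The curve is a generically \'etale double cover of the $x$-line. It has a single point over $x=\infty$, and this point is smooth because the coefficient of $x^5$ is non-zero. Every irreducible component passes through this point, so $\Gamma_y$ is geometrically integral.

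An affine singular point satisfies $x=0$, $yw=y^5$ and $w^2=y+y^5$. Such a point exists exactly when $y^8=y+y^5$, and then it is unique. In the local coordinates $x$ and $w_1=w+y^4$, the quadratic part of the equation contains the term $yxw_1$. It is therefore a product of two distinct linear forms.
\end{proof}

\begin{lemma}\label{weilpoly}
The characteristic polynomial of $\Fr$ on the first cohomology of the curve $\Gamma_1$ over $\FF_2$ is $T^4-T^3-2T+4$.
\end{lemma}
\begin{proof}
The curve has one rational point over each of $x=0$ and $x=\infty$. Elsewhere it is given by $W^2+W=x^3+1+x^{-1}$, where $W=w/x$. For $x\in\FF_4^\times$ the right hand side equals $x^{-1}$. The value $x=1$ thus gives no points over $\FF_2$ and two points over $\FF_4$. The other two elements of $\FF_4^\times$ have trace $1$ and give no points over $\FF_4$. Hence $\#\Gamma_1(\FF_2)=2$ and $\#\Gamma_1(\FF_4)=4$, so $\Tr(\Fr)=\Tr(\Fr^2)=1$. The functional equation determines the remaining coefficients.
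\end{proof}

\begin{proposition}\label{curvemonodromy}
Let $\mathcal V$ be the lisse sheaf of rank $4$ on $B_1$ formed by the first cohomology of the curves $\Gamma_y$. Its geometric monodromy representation is absolutely irreducible.
\end{proposition}
\begin{proof}
Let $V$ be the stalk of $\mathcal V$ at a geometric point over $y=1$, with its symplectic form, and let $M\subset\mathrm{Sp}(V)$ be the geometric monodromy group. By Lemma \ref{nodal}, at a root of $y^7+y^4+1$ the Jacobian has semistable reduction of toric rank one. The inertia group at such a point acts unipotently, and its invariants have codimension one \cite[Expos\'e IX, \S\S 2--3]{SGA7}. So $M$ contains a transvection $\tau\neq1$, say $\tau(u)=u+\kappa\langle u,\epsilon\rangle\epsilon$.

Let $V_1\subset V$ be the span of the $M$-orbit of $\epsilon$. By Lemma \ref{moment}, the representation $V\otimes\overline\QQ_3$ is a direct sum of irreducible ones. As $\tau-1$ has rank one, it is non-zero on exactly one summand. This summand contains $\epsilon$, so it equals $V_1\otimes\overline\QQ_3$. Thus $V_1$ is absolutely irreducible. Since $\tau$ acts non-trivially on $V_1$, the symplectic form is non-zero on $V_1$, and hence non-degenerate on it. So $V_1$ has dimension $2$ or $4$.

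Suppose that $\dim V_1=2$. Then $V=V_1\oplus V_1^\perp$. As $\tau$ is trivial on $V_1^\perp$, no constituent of $V_1^\perp$ is isomorphic to $V_1$. Every irreducible $M$-subspace of $V$ is therefore equal to $V_1$ or contained in $V_1^\perp$. The Frobenius element at $y=1$ normalises $M$ and multiplies the symplectic form by $2$. Hence it either exchanges $V_1$ and $V_1^\perp$, or preserves both.

In the first case its trace is $0$, which contradicts Lemma \ref{weilpoly}. In the second case
$$T^4-T^3-2T+4=(T^2-\alpha T+2)(T^2-\beta T+2)$$
for some $\alpha,\beta\in\QQ_3$. Then $\alpha+\beta=1$ and $\alpha\beta=-4$, so $(\alpha-\beta)^2=17$. This is impossible, as $17$ is not a square modulo $3$. We conclude that $V_1=V$.
\end{proof}

\subsection{The pencil of K3 surfaces}
Let $B_2\subset\mathbb A^1_{\FF_2}$ be defined by $t^2+t+1\neq0$. By Lemma \ref{Ysmooth}, the surfaces $Y_t$ form a smooth projective family over $B_2$. Let $\mathcal H$ be the lisse sheaf on $B_2$ formed by the orthogonal complements of the polarisation in their second cohomology. It has rank $21$ and is pure of weight $2$.

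\begin{proposition}\label{surfacemonodromy}
The geometric monodromy representation of $\mathcal H$ is absolutely irreducible.
\end{proposition}
\begin{proof}
Let $f_0$ be the sextic form defining $Y_0$. For $y\in\FF_q^\times$ put
$$\sigma_q(y)=\sum_{x\in\FF_q^\times}\psi_q\left(\frac{f_0(x,y)}{x^2y^2}\right)=\#\Gamma_y(\FF_q)-q-1.$$
For $y\in B_1(\FF_q)$ we have $\sigma_q(y)=-\Tr(\Fr_y\mid\mathcal V)$. For the at most seven other values of $y$, the Weil bound gives $\sigma_q(y)=O(\sqrt q)$, because $\Gamma_y$ is geometrically integral. Proposition \ref{curvemonodromy} and Lemma \ref{moment} therefore give
\begin{equation}\label{curvemoment}
\limsup_{q\to\infty}\ \frac1{q^2}\sum_{y\in\FF_q^\times}\sigma_q(y)^2\leq1.
\end{equation}

The sextic form defining $Y_t$ is $f_0+tx^2y^3z$. By Lemma \ref{count}, the trace of Frobenius on $\mathcal H$ at $t\in B_2(\FF_q)$ is
$$S_q(t)=\sum_{y\in\FF_q^\times}\psi_q(ty)\,\sigma_q(y).$$
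This formula defines an integer for every $t\in\FF_q$, and the orthogonality of characters gives
$$\frac1{q^3}\sum_{t\in B_2(\FF_q)}S_q(t)^2\ \leq\ \frac1{q^3}\sum_{t\in\FF_q}S_q(t)^2\ =\ \frac1{q^2}\sum_{y\in\FF_q^\times}\sigma_q(y)^2.$$
The result follows from \eqref{curvemoment} and Lemma \ref{moment}.
\end{proof}

\section{Applications}
In this section we prove the theorems of the introduction. Theorems \ref{thmB} and \ref{thmC} follow from \S 3 by studying the curve $r^2+r=\delta(\xi^2)$. Theorem \ref{thmA} also requires the monodromy computation of \S 4.

\subsection{Rational curves over the ground field}

\begin{proof}[Proof of Theorem \ref{thmC}]
In the notation of Definition \ref{defX} we have $a(x)=1+x^5$ and $b(x)=x^2$. Hence
$$\delta(x)=\frac{1\cdot x^4}{x^4}+\frac{x^2}{x^2}=0.$$
So Proposition \ref{dense} applies to $D=\PP^1_K$, with coordinate $\xi$ and with $r=0$.
\end{proof}

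\subsection{Potential density}

\begin{proof}[Proof of Theorem \ref{thmB}]
The only exponents of $x$ which can occur in $\delta(x)$ are $0,\pm1,\pm2,\pm4$. Thus every non-zero exponent of $\xi$ in $\delta(\xi^2)$ is a power of $2$ up to sign. Taking square roots of these terms repeatedly, we can write
$$\delta(\xi^2)=\alpha\xi+\frac{\beta}{\xi}+s^2+s$$
with $\alpha,\beta\in\overline K$ and $s\in\overline K[\xi,\xi^{-1}]$. Let $D$ be the smooth projective model over $\overline K$ of an irreducible component of
$$W^2+W=\alpha\xi+\frac\beta\xi.$$
The function $\xi$ is non-constant on $D$, and $r=W+s$ satisfies $r^2+r=\delta(\xi^2)$.

If $\alpha\beta=0$, then $D\cong\PP^1$. If $\alpha\beta\neq0$, put $U=\alpha\xi$, so that $D$ is given by $W^2+W=U+\alpha\beta/U$. Since $K$ is not algebraic over $\FF_2$, the field $\overline K$ has a non-trivial valuation $\ord$. Choose $\mu\in\overline K^\times$ with $\ord(\mu)<0$ and $2\ord(\mu)<\ord(\alpha\beta)$, and put $\lambda=\alpha\beta/\mu$. By Lemma \ref{nontorsion}, the curve $D$ has genus one and has two points whose difference is of infinite order.

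In both cases there is a finite extension $K'/K$ over which $D$, $\xi$ and $r$ are defined, and for which $D(K')$ is infinite. Proposition \ref{dense} then shows that $X_h(K')$ is Zariski dense.
\end{proof}

\subsection{Picard rank one}

\begin{proof}[Proof of Theorem \ref{thmA}]
The surface $X=Y_t$ is a K3 surface by Lemmas \ref{smooth} and \ref{Ysmooth}. It has the form considered in Theorem \ref{thmC}, with
$$c=x^3+y^2(x+z)+tx^2z.$$
As $K$ is infinite, $\PP^1(K)$ is Zariski dense in $\PP^1_K$. Theorem \ref{thmC} therefore implies that $X(K)$ is Zariski dense in $X$.

To compute $\rho(X)$ we may assume that $K=\FF_2(t)$, so that $X$ is the generic fibre of the family over $B_2$. The classes of line bundles span a Galois-stable subspace of $\HH^2(X_{\overline K},\QQ_3(1))$ of dimension $\rho(X)$, and this subspace contains the polarisation. Its intersection with the orthogonal complement of the polarisation is a Galois-stable subspace of dimension $\rho(X)-1$ in the generic stalk of $\mathcal H(1)$. The absolute Galois group of $K$ surjects onto $\pi_1(B_2)$, so by Proposition \ref{surfacemonodromy} this stalk is an irreducible Galois module of dimension $21$. Hence $\rho(X)$ is $1$ or $22$. The second value is excluded by Corollary \ref{not22}.
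\end{proof}

\begin{corollary}\label{generic}
For the generic quintic form $h$ over $\FF_2$, the surface $X_h$ has geometric Picard rank one.
\end{corollary}
\begin{proof}
It specialises to the surface of Theorem \ref{thmA} over $\FF_2(t)$.
\end{proof}

\end{document}
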